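\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tS}{\tilde\Sigma}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}
\title{Flat Metrics, Positivity and Eigenvalues of Cyclic Hitchin Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Labourie \cite{La07} and Loftin \cite{Lo01} identified convex $\rp^2$ structures on a closed surface with pairs $(\Sigma,U)$ consisting of a conformal structure and a holomorphic cubic differential. Loftin \cite{Lo07} then found the eigenvalues of the holonomy along a ray $\lambda U_0$, up to bounded factors, for flat geodesic loops which miss the zeros of $U_0$. Here we prove such a bound for all closed curves and in all ranks, uniformly in the Riemann surface and the differential. We also compute the limits of the bounded factors along every ray.

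Let $\Sigma$ be a closed Riemann surface of genus $g>1$, let $n\ge2$, and let $q\ne0$ be a holomorphic $n$-differential. The cyclic Higgs bundle of $q$ determines a Hitchin representation $\rho$ into $\mathbf{SL}(n,\re)$ (see Section \ref{higgs}). For $n=3$ and $q=U/2$, this is the holonomy of the $\rp^2$ structure. For $\gamma\ne1$ in $\pi_1(\Sigma)$, let $\xi_1>\dots>\xi_n$ be the absolute values of the eigenvalues of $\rho(\gamma)$, and let $\cL$ be a closed geodesic of the flat metric $|q|^{2/n}$ representing $\gamma$. For a tangent vector $v$, let $\mu_1(v)\ge\dots\ge\mu_n(v)$ be the numbers $2\Real\alpha(v)$, where $\alpha$ runs over the $n$-th roots of $q$, and put
$$\ell_j=\int_\cL\mu_j(\dot\cL).$$

\begin{thm}\label{uniform}
There is a constant $C$, depending only on $n$ and $g$, such that for all $\Sigma$, $q$, $\gamma$ and $j$,
$$|\log\xi_j-\ell_j|\le C\,\frac Ls.$$
Here $L$ is the length of $\cL$, and $s$ is the length of the shortest closed geodesic of $|q|^{2/n}$.
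\end{thm}

The right side does not change when $q$ is multiplied by a constant. Thus the theorem of \cite{Lo07} is the case of a single ray, with $n=3$ and $\cL$ disjoint from the zeros.

To state the second result, fix $1\le k<n$. If $\cL$ meets no zero, put $\kappa_k=1$. Otherwise $\cL$ is a cyclic chain of saddle connections $\cL_1,\dots,\cL_l$. Let $d_i$ be the order of the zero between $\cL_i$ and $\cL_{i+1}$, and let $\Theta_i$ be the angle there, measured counterclockwise from $\cL_{i+1}$ to $\cL_i$. A \emph{marking} of $\cL_i$ is an angle $\phi\in[-\frac\pi n,\frac\pi n]$ such that $(-1)^{k-1}q$ is positive on the vector $e^{\ii\phi}\dot\cL_i$. Each $\cL_i$ has one or two markings. For markings $\phi$ of $\cL_i$ and $\phi'$ of $\cL_{i+1}$, the number
$$m=\frac n{2\pi}(\Theta_i-\pi+\phi-\phi')$$
is an integer in $[-1,d_i+1]$. Define a matrix $A_i$, of size at most $2\times2$, by
\begin{equation}\label{sines}
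A_i(\phi,\phi')=\prod_{a=1}^k\prod_{b=1}^{n-k}
\frac{\sin\frac{\pi(m+a+b-1)}{n+d_i}}{\sin\frac{\pi(a+b-1)}{n+d_i}},
\end{equation}
and let $\kappa_k$ be the spectral radius of $A_1\cdots A_l$.

\begin{thm}\label{exact}
Fix $\Sigma$, $q$ and $\gamma$. Then $\kappa_k\ge1$, and there is $c>0$ such that the eigenvalues for the differential $t^nq$ satisfy
$$\xi_1\cdots\xi_k=\kappa_k\,e^{t(\ell_1+\dots+\ell_k)}\bigl(1+O(e^{-ct})\bigr)
\quad\mbox{as }t\to\infty.$$
Here the $\ell_j$ are computed from $q$.
\end{thm}

Theorem \ref{split} below extends Theorem \ref{uniform}, and the exponential convergence in Theorem \ref{exact}, to all split real simple Lie groups.

For paths avoiding the zeros, Loftin's result was carried to higher rank by Collier and Li \cite{CL}, and Mochizuki \cite{Mo} treated non-critical paths for much more general Higgs bundles. For arbitrary closed curves, the best earlier results we know have the form $\log\xi_j=t\ell_j+o(t)$ for each fixed $\gamma$. This is due to Loftin, Tamburelli and Wolf \cite{LTW} for $n=3$, and to Ma \cite{Ma} for $n=4$. Ma lists general $n$ and the group $G_2$ as open cases. For $n=3$, Reid \cite{Re} also allows sequences along which the Riemann surfaces and the rescaled differentials converge.

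The proof of Theorem \ref{uniform} uses no local model at the zeros. We steer paths to infinity between the zeros, and so locate $2n$ points of the flag curve of $\rho$. Total positivity then traps the rest of the curve. This is a higher rank counterpart of the degeneration of convex domains to triangles used by Nie \cite{Nie} and Reid \cite{Re}, and we follow Reid in viewing the limiting lengths as Finsler lengths. For Theorem \ref{exact} we compare with the differential $y^d\,dy^n$ on $\co$, as in \cite{DW,LTW,Ma}. We avoid multiplying Stokes matrices (computed for this model in \cite{GIL}) by taking determinants of rotated recessive solutions. That device comes from the theory of ODEs with polynomial coefficients \cite{Si,DDT}.

We do not treat the non-cyclic rays in the Hitchin section. Nor do we describe the degenerations along which $s$ stays bounded, for which Theorem \ref{uniform} gives only an upper bound on the eigenvalues.

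\section{The boundary of the Hitchin component}
Parreau \cite{Pa} compactifies the Hitchin component by the projective classes of the functions $\gamma\mapsto(\log\xi_1,\dots,\log\xi_n)$. For $n\ge3$, the norm of $(\ell_1,\dots,\ell_n)$ is comparable to $L$. Theorem \ref{uniform} therefore gives the following.

\begin{cor}
Let $n\ge3$, and let $(\Sigma_i,q_i)$ be marked Riemann surfaces of genus $g$ with $n$-differentials, such that $s\to\infty$. Then the representations converge in Parreau's compactification if and only if the functions $\gamma\mapsto(\ell_1,\dots,\ell_n)$ converge projectively, and the limits agree.
\end{cor}

The surfaces $\Sigma_i$ may degenerate here, and the zeros of $q_i$ may collide.

The order of the error in Theorem \ref{uniform} is optimal. As $t\to0$, the representation of $t^nq$ becomes Fuchsian, and the error for $j=1$ tends to $\frac{n-1}2$ times the hyperbolic length of $\gamma$. For fixed $(\Sigma,q)$ this is comparable to $L/s$. Taking $L=s$ on surfaces of large hyperbolic systole, we also see that $C$ must depend on $g$.

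The error need not vanish as $t\to\infty$ either. The product (\ref{sines}) equals $0$ for $m=-1,d_i+1$ and equals $1$ for $m=0,d_i$. By strict concavity of $\log\sin$, it exceeds $1$ for $0<m<d_i$. Mark each $\cL_i$ by its angle in $(-\frac\pi n,\frac\pi n]$. Since $\pi\le\Theta_i\le\pi+2\pi d_i/n$, we then have $0\le m\le d_i$ at every zero. So the nonnegative matrix $A_1\cdots A_l$ has a diagonal entry at least $1$, and $\kappa_k\ge1$. The inequality is strict if at some zero both angles of $\cL$ are at least $\pi+2\pi/n$.

\section{Cyclic Higgs bundles and flag curves}\label{higgs}
Fix a square root of the canonical bundle $K$, and let $E=\bigoplus_{j=1}^nK^{\nu_j}$ with $\nu_j=\frac{n+1}2-j$. The Higgs field $\Phi$ maps each summand to the next by $1$, and the last to the first by $q$. The harmonic metric gives a flat connection $D=\nabla+\Phi+\Phi^*$, whose holonomy is $\rho$ \cite{Hi}. We let $\rho(\gamma)$ act by push-forward on the flat sections over the universal cover $\tS$.

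The harmonic metric is diagonal \cite{Ba}. In a coordinate $y$ with $q=Q\,dy^n$, write $|dy^{\nu_j}|^2=e^{-w_j}$, so that $\sum w_j=0$. Hitchin's equation is
\begin{equation}\label{toda}
w_{y\bar y}=\nabla V(w),\qquad
V(w)=\sum_{j<n}e^{w_j-w_{j+1}}+|Q|^2e^{w_n-w_1}.
\end{equation}
Let $u_j$ be the unit vector along $dy^{\nu_j}$. Then $\nabla u_j=\frac12(\bar\partial-\partial)w_j\,u_j$, and
$$\Phi u_j=e^{(w_j-w_{j+1})/2}u_{j+1}\,dy\quad(j<n),\qquad
\Phi u_n=Qe^{(w_n-w_1)/2}u_1\,dy.$$

A \emph{flat coordinate} is a coordinate $z$ with $q=dz^n$. Put $\zeta^x=e^{2\pi\ii x/n}$, and in such a coordinate let
$$e_a=n^{-\frac12}\sum_j\zeta^{-a\nu_j}u_j,\qquad a\in\mathbb Z.$$
Any $n$ consecutive $e_a$ form a unitary frame, and $e_{a+n}=(-1)^{n-1}e_a$. Changing the flat coordinate, or the branch of $dz^{1/2}$, shifts the index and multiplies all the $e_a$ by a common sign. In this frame
\begin{equation}\label{conn}
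D=d+H+B,\qquad H(v)e_a=2\Real\bigl(\zeta^{-a}dz(v)\bigr)e_a,
\end{equation}
where $|B|=O(|w|+|dw|)$ as long as $w$ is bounded.

We fix $k$ and use the same letters for the induced operators on $\Lambda^kE$. The largest eigenvalue of $H(v)$ on $\Lambda^kE$ is
$$F(v)=\mu_1(v)+\dots+\mu_k(v).$$
This is a sublinear function of $v$, and is the same function in every flat coordinate. We write $F(\sigma)$ for its integral along a path $\sigma$.

The flat metric makes $\tS$ a Gromov hyperbolic CAT(0) plane. By Labourie \cite{La06} and Fock--Goncharov \cite[Theorem 1.15]{FG}, there is a continuous equivariant map $p\mapsto\cF(p)$, from the circle $\partial\tS$ to complete flags of real flat sections, with the two properties below. Let $\omega_p$ be a generator of $\Lambda^k\cF^k(p)$.

\begin{itemize}
\item[(A)] (Anosov property.) If a flat section $\omega$ of $\Lambda^kE$ is not a multiple of $\omega_p$, then $|\omega_p|/|\omega|\to0$ along every quasi-geodesic ray ending at $p$. If $p$ is the attracting fixed point of $\gamma$, then $\rho(\gamma)\omega_p=\pm\xi_1\cdots\xi_k\,\omega_p$.
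\item[(P)] (Positivity.) Let $p',p_1,p_2,p_3$ be distinct and cyclically ordered. Then there is a basis $b_1,\dots,b_n$ with $\cF^j(p_1)=\langle b_1,\dots,b_j\rangle$ and $\cF^j(p')=\langle b_{n-j+1},\dots,b_n\rangle$ for all $j$, in which $\cF(p_2)=u\cF(p_1)$ and $\cF(p_3)=uu'\cF(p_1)$. Here $u,u'$ are lower triangular unipotent matrices all of whose minors are nonnegative.
\end{itemize}

\section{Limits of the harmonic metrics}\label{metrics}
Let $r(x)$ be the flat distance from $x\in\tS$ to the zeros of $q$. A ball of radius less than $s/2$ embeds in $\Sigma$, and so contains at most $N=n(2g-2)$ zeros. The positive constants $C,c$ may change from line to line. They depend only on $n$ and $g$, except in Proposition \ref{model} and Section \ref{zero}, where they may depend on $\Sigma$, $q$ and $\gamma$.

Estimates like the following appear in \cite{CL,Mo}. We include a proof for the sake of uniformity.

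\begin{prop}\label{decay}
In a flat coordinate, $V(w)\le C(1+r^{-2})$. Where $r\ge1$, we have $|w|+|dw|+|B|\le Ce^{-cr}$.
\end{prop}

\begin{proof}
Here $V$ is a sum of exponentials of linear forms, the largest of which is at least $c|w|$. Hence $\langle w,\nabla V\rangle\ge c|w|V-C$, and $|\nabla V|\ge cV$ when $V\ge C$. Since $\log V$ is convex, (\ref{toda}) gives
$$(\log V(w))_{z\bar z}\ge|\nabla V|^2/V\ge cV\qquad\mbox{where }V\ge C.$$
Center $z$ at $x$, let $a=r(x)/2$, and put $\varphi=a^2/(a^2-|z|^2)^2$, so that $(\log\varphi)_{z\bar z}=2\varphi$. At a maximum of $V/\varphi$ in $|z|<a$, either $V\le C$ or $cV\le2\varphi$. Thus $V/\varphi\le C(1+a^2)$, which gives the first bound.

It follows that $w$ is bounded where $r\ge\frac12$. The function $V$ is strictly convex on $\{\sum w_j=0\}$, with a nondegenerate minimum at $0$. So in this region
$$(|w|^2)_{z\bar z}\ge2\langle w,\nabla V\rangle\ge c|w|^2.$$
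Comparison with a multiple of $\cosh(c'\Real z)\cosh(c'\Imag z)$ on the disk $|z|\le r(x)-\frac12$, for small $c'$, gives $|w|\le Ce^{-cr}$. Interior elliptic estimates give the same bound for $dw$.
\end{proof}

\begin{cor}\label{lip}
If $d(x,x')\le\min(1,s/10)$, then $|\omega(x')|\le C|\omega(x)|$ for every flat section $\omega$ of $\Lambda^kE$.
\end{cor}

\begin{proof}
Let $a=\min(1,s/10)$. At most $N$ zeros lie within $3a$ of $x$. So some circle about $x$, of radius between $a$ and $2a$, satisfies $r\ge a/(2N+2)$. This circle consists of Euclidean arcs of radii at most $2a$. Their angles add up to $2\pi$ plus the excess angles of the enclosed zeros, and so to at most $2\pi(2g-1)$. Since $|d\log|\omega||\le C\sqrt V\le C/a$ on the circle, $|\omega|$ varies there by a bounded factor.

The function $|\omega|^2$ is subharmonic, being the composition of a harmonic map with a convex function on the symmetric space. Hence parallel transport from a point of the circle to any point of the disk has bounded norm. The same argument for the dual bundle bounds the inverse.
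\end{proof}

Now fix $q$ and a zero of order $d$. Let $4r_0$ be the length of the shortest saddle connection of $q$. Measuring distances with $t^nq$, let $\Omega_t$ be the disk of radius $2r_0t$ about the zero. Choose a coordinate $y$ on $\Omega_t$ with $t^nq=y^d\,dy^n$, depending on $t$ only through a positive factor. The disks $\Omega_t$ then exhaust $\co$. Let $w^t$ be the solution of (\ref{toda}) on $\Omega_t$ given by the harmonic metric.

\begin{prop}\label{model}
There is a solution $w^\infty$ of (\ref{toda}) on $\co$ for $y^d\,dy^n$, invariant under $y\mapsto e^{2\pi\ii/(n+d)}y$, with the following property. In the frames $u_j$, the connection forms of $w^t$ and $w^\infty$ differ by $O(e^{-ct})$ on $\{r\le r_0t\}$. Here forms are measured by $|dy|$ where $r\le1$, and by the flat metric where $r\ge1$.
\end{prop}

\begin{proof}
The difference of two solutions of (\ref{toda}) does not depend on the coordinate. Its squared norm is subharmonic, because $V$ is convex. For $t'\ge t$, Proposition \ref{decay} gives $|w^t-w^{t'}|\le Ce^{-ct}$ on $\partial\Omega_t$, and hence on $\Omega_t$. So $w^t$ converges to a solution $w^\infty$, with $|w^t-w^\infty|\le Ce^{-ct}$ on $\Omega_t$. Interior estimates, on disks of a fixed size in the stated metrics, bound the derivative of the difference in the same way.

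Proposition \ref{decay} also holds for $w^\infty$. So the difference between $w^\infty$ and its rotation tends to $0$ at infinity, and vanishes by the maximum principle.
\end{proof}

\section{Paths in the flat metric}
For $n=3$ the next fact is used in \cite{Re}; see also \cite{PS}.

\begin{lem}\label{finsler}
Among piecewise geodesic paths from $x$ to $x'$ in $\tS$, the geodesic $[x,x']$ minimizes $F$.
\end{lem}

\begin{proof}
Let $y$ lie on a given geodesic segment, and let $y'$ be a sufficiently close point of that segment. Let $z$ be the last common point of $[x,y]$ and $[x,y']$. The triangle $zyy'$ has no zero in its interior. It also has no interior angle greater than $\pi$ along $[z,y]$, since for $y'$ close to $y$ the geodesic $[x,y']$ would pass through such a corner. So it is a Euclidean triangle, possibly degenerate. Sublinearity gives
$$F([x,y'])\le F([x,y])+F([y,y']),$$
and also the inequality with $y$ and $y'$ exchanged. Cover each segment of the path by finitely many such neighborhoods and add.
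\end{proof}

Put $\epsilon=\pi/(20n)$ and $R(x)=\min(r(x),s/10)$.

\begin{lem}\label{steer}
There is $\eta=\eta(n,g)>0$ with the following property. For each $x$ with $r(x)>0$ and each direction $\theta$ at $x$, there is an infinite piecewise straight path $\sigma$ from $x$ such that:
\begin{enumerate}
\item $r\ge\eta R(x)$ along $\sigma$;
\item in the flat coordinate continued along $\sigma$, the direction of $\sigma$ stays within $\epsilon$ of $\theta$.
\end{enumerate}
If $\sigma$ is embedded, then every geodesic $[x,\sigma(\tau)]$ leaves $x$ within $3\epsilon$ of $\theta$.
\end{lem}

\begin{proof}
Let $R=R(x)$ and $a=\epsilon/(10N)$. Suppose that we have reached a point $y$ with $r(y)\ge aR$. Consider the geodesic segments of length $R$ from $y$ with directions within $\epsilon$ of $\theta$. Suppose one of them passes within $a^2R$ of a zero $z$, or ends within $aR$ of $z$. By CAT(0) comparison, its angle with $[y,z]$ is at most $\arcsin a\le2a$. At most $N$ zeros lie within $2R$ of $y$, so these directions have measure at most $4aN<2\epsilon$. Follow any other segment, and repeat. This gives $\sigma$, with $\eta=a^2$.

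Now suppose that $\sigma$ is embedded, and that $[x,\sigma(\tau)]$ and $\sigma$ leave $x$ in different directions. Follow the geodesic until it next meets $\sigma([0,\tau])$. The two arcs bound a disk, with angles $\vartheta$ at $x$ and $\vartheta'$ at the other vertex. The curvature in the disk and the turning along the geodesic side are nonpositive. The total signed turning along $\sigma$ is at most $2\epsilon$. Gauss--Bonnet gives $\vartheta+\vartheta'\le2\epsilon$.
\end{proof}

\section{ODE estimates}\label{ode}
Fix $x$ with $R(x)\ge R_0$, where $R_0=R_0(n,g)\ge3$ is large, and fix a flat coordinate at $x$. The eigenvalues of $H(v)$ on $E$ are distinct unless $\arg v\in\frac\pi n\mathbb Z$. For $i$ modulo $2n$, let $\theta_i=(i-\frac12)\pi/n$. Let $\cE_i$ be the flag in $E_x$ obtained by listing the $e_a$ in order of decreasing eigenvalue in the direction $\theta_i$. The flags $\cE_i$ and $\cE_{i+n}$ are opposite.

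Let $\sigma_i$ be the path given by Lemma \ref{steer} for $\theta_i$. By Proposition \ref{decay}, along these paths
$$|B|\le\delta:=Ce^{-cR(x)},$$
and $\delta$ is as small as we like if $R_0$ is large. We measure distances between subspaces using the harmonic metric at $x$.

\begin{prop}\label{vertices}
Each $\sigma_i$ is an embedded quasi-geodesic. If $p_i$ is its endpoint, then $\cF(p_i)$ is within $C\delta$ of $\cE_i$.
\end{prop}

\begin{proof}
Along $\sigma_i$, a flat section of $\Lambda^kE$ solves $\dot\omega=-(H+B)\omega$. The top eigenline of $H$ is constant in the frame $e_a$. There is $b=b(n)>0$ such that $F\ge b$ and all other eigenvalues are at most $F-2b$. Write $\omega=\omega'+\omega''$, where $\omega'$ is the component in the top eigenline. Then
$$\tfrac d{d\tau}|\omega'|\le-F|\omega'|+\delta|\omega|,\qquad
\tfrac d{d\tau}|\omega''|\ge(2b-F)|\omega''|-\delta|\omega|.$$
Assume $4\delta\le b$, and consider the cone $|\omega''|\le(4\delta/b)|\omega'|$. In the cone, and outside its interior, respectively,
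\begin{equation}\label{cone}
\tfrac d{d\tau}\log|\omega'|\le-F+\tfrac12b,\qquad
\tfrac d{d\tau}\log|\omega''|\ge-F+\tfrac32b.
\end{equation}
So a solution which leaves the cone never returns. Take solutions with $\omega''(T)=0$ and $|\omega(0)|=1$, and let $T\to\infty$ along a subsequence. We obtain a nonzero solution $\omega_0$ which stays in the cone for all time.

For this solution, $\frac d{d\tau}\log|\omega_0|\le-F+C\delta\le-b/2$. Hence $\sigma_i$ is embedded, and by Corollary \ref{lip} it is a quasi-geodesic. If $\omega_{p_i}(x)$ were outside the cone, (\ref{cone}) would give $|\omega_0|/|\omega_{p_i}|\to0$, contrary to (A). So $\omega_{p_i}(x)$ lies in the cone. This holds for every $k$.
\end{proof}

\begin{prop}\label{edges}
For every $p\in\partial\tS$ there is a unit vector $v$ at $x$, making an angle at most $\pi/3$ with the geodesic ray $[x,p)$, such that the line of $\omega_p(x)$ is within $C\delta$ of the top eigenspace of $H(v)$ on $\Lambda^kE_x$.
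\end{prop}

\begin{proof}
By Lemma \ref{steer}, the ray $[x,p_i)$ leaves $x$ within $3\epsilon$ of $\theta_i$. Geodesic rays from $x$ cannot meet again after they separate. So these $2n$ rays cut $\tS$ into sectors, the points $p_i$ are distinct and cyclically ordered, and $[x,p)$ lies in one of the closed sectors. Say it lies between $[x,p_i)$ and $[x,p_{i+1})$. Let $v$ have argument $i\pi/n$. Its angle with $[x,p)$ is at most $\frac\pi{2n}+3\epsilon<\frac\pi3$.

Call $j$ a \emph{gap} if $\mu_j(v)>\mu_{j+1}(v)$, or if $j$ is $0$ or $n$. For a gap, $\cE_i^j=\cE_{i+1}^j$. We claim that $\cF^j(p)$ is within $C\delta$ of this subspace. If $p$ is $p_i$ or $p_{i+1}$, this is Proposition \ref{vertices}. Otherwise apply (P) to $p_{i+n},p_i,p,p_{i+1}$, scaling the $b_j$ to have unit length at $x$. Since $\cE_i$ and $\cE_{i+n}$ are opposite, Proposition \ref{vertices} shows that this basis is within $C\delta$ of a unitary basis adapted to $\cE_i$.

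Let $\Delta_J$ denote the minor with rows $J$ and columns $J_0=\{1,\dots,j\}$. The Pl\"ucker coordinates of $\cF^j(p)$ and $\cF^j(p_{i+1})$ are $\Delta_J(u)$ and $\Delta_J(uu')$. Both equal $1$ for $J=J_0$. Every term in the Cauchy--Binet expansion of $\Delta_J(uu')$ is nonnegative, and one of them is $\Delta_J(u)$. So for $J\ne J_0$,
\begin{equation}\label{monotone}
0\le\Delta_J(u)\le\Delta_J(uu')\le C\delta,
\end{equation}
where the last step uses that $\cF^j(p_{i+1})$ is within $C\delta$ of $\cE_i^j$. This proves the claim.

Let $j\le k\le j'$ be the nearest gaps. Then $\cF^k(p)$ is within $C\delta$ of a $k$-plane between $\cE_i^j$ and $\cE_i^{j'}$. The $k$-th exterior power of any such plane lies in the top eigenspace of $H(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $\lambda=\log(\xi_1\cdots\xi_k)\ge0$ and $\ell=F(\cL)=\ell_1+\dots+\ell_k$. It suffices to show $|\lambda-\ell|\le CL/s$ for each $k$. If $s\le10R_0$, then Corollary \ref{lip} gives $\lambda\le CL/s$, and also $0\le\ell\le2nL\le CL/s$. So assume $s>10R_0$.

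Let $p$ be the attracting fixed point of $\gamma$, and put $f=-\log|\omega_p|$. Let $\beta$ be a Busemann function at $p$, with the sign chosen so that it increases toward $p$. Then
$$f(\gamma x)=f(x)+\lambda,\qquad\beta(\gamma x)=\beta(x)+L.$$
Call a sequence $x_0,x_1,\dots$ \emph{admissible} if $d(x_i,x_{i+1})=1$ and $\beta(x_{i+1})\ge\beta(x_i)+\frac13$. Such a sequence has $d(x_i,x_j)\ge|i-j|/3$. We claim that
\begin{equation}\label{sum}
\sum_{i<m}e^{-cR(x_i)}\le C(1+m/s).
\end{equation}
Divide the indices into blocks of length $\lfloor s/10\rfloor$. At most $N$ zeros lie within $s/3$ of the first point of a block. For each such zero $z$ we have $\sum_ie^{-cd(x_i,z)}\le C$. All other zeros are at distance at least $s/5$ from the block. So each block contributes at most $CN+se^{-cs/10}\le C$, which proves (\ref{sum}).

Fix $x_0$ on the axis of $\gamma$ which covers $\cL$. For any geodesic segment $[x,x']$ of unit length,
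$$f(x')-f(x)\le F([x,x'])+Ce^{-cR(x)}.$$
This follows from (\ref{conn}) and Proposition \ref{decay} if $r(x)\ge2$, and from Corollary \ref{lip} otherwise. Add these inequalities over $m$ unit steps along the axis, use (\ref{sum}), and let $m\to\infty$. We get $\lambda\le\ell+CL/s$.

For the lower bound we construct an admissible sequence with
\begin{equation}\label{step}
f(x_{i+1})-f(x_i)\ge F([x_i,x_{i+1}])-Ce^{-cR(x_i)}.
\end{equation}
If $R(x_i)<R_0$, move a unit distance along $[x_i,p)$. Then (\ref{step}) follows from Corollary \ref{lip}. If $R(x_i)\ge R_0$, move a unit distance in the direction $v$ of Proposition \ref{edges}. Parallel transport along this step is $e^{-H(v)}+O(\delta)$. Thus
$$|\omega_p(x_{i+1})|\le(e^{-F(v)}+C\delta)\,|\omega_p(x_i)|,$$
which gives (\ref{step}). To check admissibility, let $y$ be the point of $[x_i,p)$ at distance $3$ from $x_i$. The law of cosines gives $d(x_{i+1},y)\le\sqrt7<\frac83$. Hence $\beta(x_{i+1})\ge\beta(y)-\frac83=\beta(x_i)+\frac13$.

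The sequence is a quasi-geodesic along which $\beta\to\infty$. So it converges to $p$ and stays at a bounded distance from the axis. Choose $j=j(m)$ such that $d(x_m,\gamma^jx_0)=O(1)$, where $O(1)$ now means bounded as $m\to\infty$. Comparing values of $\beta$ gives $m\le3jL+O(1)$. Lemma \ref{finsler} gives $\sum_{i<m}F([x_i,x_{i+1}])\ge j\ell-O(1)$. By (\ref{step}) and (\ref{sum}),
$$j\lambda=f(x_m)-f(x_0)+O(1)\ge j\ell-CjL/s-O(1).$$
Divide by $j$ and let $m\to\infty$.
\end{proof}

\section{Holonomy across a zero}\label{zero}
We now prove Theorem \ref{exact}. Lengths and $F$ are measured with $t^nq$, while $\ell=\ell_1+\dots+\ell_k$ refers to $q$. For a geodesic segment $\sigma$, let $P(\sigma)$ be $e^{-F(\sigma)}$ times the parallel transport in $\Lambda^kE$ from the end of $\sigma$ to its beginning, written in the unitary frames above. Then $P$ is multiplicative under concatenation, and $P(\cL)$ is conjugate to $e^{-t\ell}\Lambda^k\rho(\gamma)$.

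By Propositions \ref{decay} and \ref{model}, $\|P(\sigma)\|\le C$ for all subsegments of $\cL$, uniformly for large $t$. Indeed, $e^{-cr}$ has bounded integral along $\cL$, and the connection forms are bounded where $r\le1$. The same bound holds for geodesic segments through the origin in the model $w^\infty$.

Let $\Pi_i$ be the orthogonal projection onto the top eigenspace of $H(\dot\cL_i)$. Remove a segment of length $r_0t$ from each end of $\cL_i$. On the remaining part $B=O(e^{-ct})$, so Duhamel's formula gives $P=\Pi_i+O(e^{-ct})$ there. If $\cL$ meets no zero, the same argument shows that $P(\cL)$ is within $O(e^{-ct})$ of a nonzero projection, up to sign. This proves the theorem in that case.

Consider the zero between $\cL_i$ and $\cL_{i+1}$. In its model, let $P_R$ be the value of $P$ on the path which enters along $\cL_i$ from radius $R$ and leaves along $\cL_{i+1}$ to radius $R$. By Proposition \ref{model} and Duhamel's formula, the actual value of $P$ on this part of $\cL$, for $R=r_0t$, is $P_{r_0t}+O(e^{-ct})$. Proposition \ref{decay} gives
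$$\Pi_iP_{R+\tau}\Pi_{i+1}=\Pi_iP_R\Pi_{i+1}+O(e^{-cR}),\qquad0\le\tau\le1.$$
So $\Pi_iP_R\Pi_{i+1}$ converges exponentially fast to a limit $S_i$. Write $\operatorname{spr}$ for the spectral radius. Since eigenvalues depend H\"older continuously on a matrix,
\begin{equation}\label{limit}
e^{-t\ell}\xi_1\cdots\xi_k=\operatorname{spr}(S_1\cdots S_l)+O(e^{-ct}).
\end{equation}

It remains to compute $S_i$. Let $M=n+d_i$. Use the flat coordinate $z=\frac nMy^{M/n}=re^{\ii\theta}$, with $\theta\in\re$, on the universal cover of the punctured model plane.

\begin{lem}\label{recessive}
For each $a\in\mathbb Z$, the model has a unique flat section $\psi_a$ such that
$$e^{2\Real(\zeta^{-a}z)}\psi_a-e_a\to0\quad\mbox{as }r\to\infty,\qquad
\Bigl|\theta-\frac{2\pi a}n\Bigr|\le\pi-\frac\pi n.$$
The volume element $\Delta=e_a\wedge\dots\wedge e_{a+n-1}$ does not depend on $a$, and
\begin{equation}\label{vandermonde}
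\psi_{a_1}\wedge\dots\wedge\psi_{a_n}
=\Delta\prod_{j<j'}\frac{\sin(\pi(a_{j'}-a_j)/M)}{\sin(\pi(j'-j)/M)}.
\end{equation}
\end{lem}

\begin{proof}
From a point $z_0$ of the sector, follow the ray $z_0+\tau\zeta^a$. Along it $r\ge|z_0|\sin\frac\pi n$, and $\int|B|\to0$ uniformly as $|z_0|\to\infty$. On this ray $H\le2$ and $He_a=2e_a$. The function $\chi=e^{2\Real(\zeta^{-a}z)}\psi$ comes from a flat section $\psi$, and tends to $e_a$, exactly when it is a bounded solution of
$$\chi(\tau)=e_a+\int_\tau^\infty e^{(H-2)(\tau'-\tau)}B\chi(\tau')\,d\tau'.$$
Iteration gives a unique such solution, and $|\chi-e_a|\le\exp(\int|B|)-1$. Far out, two such rays are joined by segments of fixed length on which $B\to0$. So the flat section found on one ray has the required limit on the other, and by uniqueness it does not depend on the ray. This constructs $\psi_a$.

The rotation $y\mapsto e^{2\pi\ii/M}y$ acts by $z\mapsto\zeta z$. It lifts to an automorphism of $(E,D)$ which pushes $e_a$ to $e_{a+1}$, and hence $\psi_a$ to $\psi_{a+1}$. On the fiber at $y=0$ it multiplies $dy^{\nu_j}$ by $e^{-2\pi\ii\nu_j/M}$. Therefore
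$$\psi_a(0)=\sum_jc_je^{-2\pi\ii a\nu_j/M}dy^{\nu_j}$$
for some constants $c_j$. Vandermonde's formula gives (\ref{vandermonde}) up to a constant factor. The ray $\theta=\pi(n+1)/n$ lies in the sectors of all of $\psi_1,\dots,\psi_n$. Letting $r\to\infty$ on it gives $\psi_1\wedge\dots\wedge\psi_n=e_1\wedge\dots\wedge e_n$, which fixes the factor. That $\Delta$ is independent of $a$ follows from $e_{a+n}=(-1)^{n-1}e_a$.
\end{proof}

Let the outgoing ray be $\theta=\theta_0$, so that the incoming ray is $\theta=\theta_0+\Theta_i$. For a list $I$ of indices, write $e_I$ and $\psi_I$ for the corresponding wedge products. The image of $\Pi_{i+1}$ has a basis of vectors $e_I$, one for each marking $\phi'$ of $\cL_{i+1}$, where
$$I=(a,\dots,a+k-1),\qquad\tfrac{2\pi}n\bigl(a+\tfrac{k-1}2\bigr)=\theta_0+\phi'.$$
The image of $\Pi_i$ has a basis of vectors $e_{I'}$, one for each marking $\phi$ of $\cL_i$, where
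$$I'=(b-k,\dots,b-1),\qquad\tfrac{2\pi}n\bigl(b-\tfrac{k+1}2\bigr)=\theta_0+\Theta_i-\pi+\phi.$$
Subtracting gives $b=a+k+m$, with $m$ as in the introduction. Let $J=(b,\dots,b+n-k-1)$, so that $e_{I'}\wedge e_J=\Delta$.

The outgoing ray lies in the sectors of Lemma \ref{recessive} for all indices in $I$, and the incoming ray lies in those for all indices in $J$. Let $F_+$ and $F_-$ be the values of $F$ on the outgoing and incoming unit tangent vectors. As $R\to\infty$, we have $e^{RF_+}\psi_I\to e_I$ at the outgoing endpoint, and $e^{RF_-}\psi_J\to e_J$ at the incoming endpoint. The map $P_R$ is bounded, and it sends $e^{RF_+}\psi_I$ to $e^{-RF_-}\psi_I$. Hence
$$(P_Re_I)\wedge e_J\to\psi_I\wedge\psi_J=A_i(\phi,\phi')\,\Delta,$$
where the equality is (\ref{vandermonde}). So $A_i$ is the matrix of $S_i$ in these bases.

By Section \ref{higgs}, the bases used at the two ends of a saddle connection agree up to a common sign. Thus $\operatorname{spr}(S_1\cdots S_l)=\kappa_k$. We saw in Section 2 that $\kappa_k\ge1$, so (\ref{limit}) proves Theorem \ref{exact}. \qed

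\section{Other split groups}
Let $G$ be a split real simple Lie group of adjoint type, with Coxeter number $h$ and closed Weyl chamber $\mathfrak a^+$. Let $\alpha_i$, $i\ge1$, be the simple roots, and let $\alpha_0$ be the lowest root. A holomorphic $h$-differential $q\ne0$ determines a cyclic Higgs bundle in the Hitchin section, whose harmonic metric reduces to the maximal torus \cite{Ba}. Let $\rho$ be its holonomy.

In a flat coordinate and a suitable unitary gauge,
$$\Phi=\sum_{i\ge0}e^{\alpha_i(w)/2}X_i\,dz.$$
Here the $X_i$ are constant nonzero root vectors, scaled so that $X=\sum X_i$ commutes with $X^*$. Hitchin's equation becomes $w_{z\bar z}=\nabla V(w)$, with $V=\sum|X_i|^2e^{\alpha_i(w)}$ and $\nabla V(0)=0$. Equation (\ref{conn}) holds with $H=X\,dz+X^*d\bar z$. By Kostant \cite{Ko}, $X$ is regular semisimple and is conjugate to $e^{2\pi\ii/h}X$. So the conjugate $\mu(v)\in\mathfrak a^+$ of $H(v)$ does not depend on the flat coordinate. Let $\operatorname{Jd}\colon G\to\mathfrak a^+$ be the Jordan projection.

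\begin{thm}\label{split}
There is a constant $C$, depending only on $G$ and $g$, such that for all $\Sigma$, $q$ and $\gamma$,
$$\Bigl\|\operatorname{Jd}\rho(\gamma)-\int_\cL\mu(\dot\cL)\Bigr\|\le C\,\frac Ls.$$
Along each ray $t^hq$, the difference on the left converges as $t\to\infty$, with error $O(e^{-ct})$ for some $c=c(\Sigma,q,\gamma)>0$.
\end{thm}

\begin{proof}
We give the replacements needed in the arguments above.

\emph{Representations.} For each simple root $\alpha_k$, replace $\Lambda^k\co^n$ by a representation $W_k$ with two properties. Its highest weight $\varpi_k$ has multiplicity one and is a positive multiple of the $k$-th fundamental weight. It also has a basis of weight vectors in which the totally positive lower unipotent semigroup acts by nonnegative matrices. In simply laced type, the canonical basis of an irreducible representation has this property \cite[\S3]{Lu}. In the other types, restrict such a representation from the simply laced group of which $G$ is a folding.

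Now $F=\varpi_k\circ\mu$ is the top eigenvalue of $H$ on $W_k$, and $\lambda=\varpi_k(\operatorname{Jd}\rho(\gamma))$. Flags become Borel subgroups, and $\omega_p$ spans the highest weight line of $\cF(p)$. Properties (A) and (P) hold, with $u,u'$ in the totally positive semigroup \cite[Theorem 1.15]{FG}, \cite[\S6]{GW}.

\emph{Metrics.} Section \ref{metrics} uses only that $V$ is a positive combination of exponentials of linear forms, the largest of which is at least $c|w|$, and that $\nabla V(0)=0$. It applies with $h$ in place of $n$.

\emph{Directions.} A root $\alpha$ of the Cartan subalgebra centralizing $X$ satisfies $\alpha(H(v))=2\Real(\alpha(X)dz(v))$, with $\alpha(X)\ne0$. So $H(v)$ is regular outside finitely many directions. Replace $\frac\pi n\mathbb Z$ by a finite set of directions which contains these, is invariant under $v\mapsto-v$, and divides the circle into arcs of length at most $\pi/2$. Let the $\theta_i$ be the midpoints of the arcs, and let $\epsilon$ be one twentieth of the shortest arc. Let $\cE_i$ be the Borel subgroup determined by $H$ in the direction $\theta_i$. Lemmas \ref{finsler} and \ref{steer} and Proposition \ref{vertices} then hold with the same proofs.

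\emph{Positivity.} In Proposition \ref{edges}, replace $p_{i+n}$ by the endpoint for the direction $\theta_i+\pi$, and call $j$ a gap if $\alpha_j(\mu(v))>0$. An element of $G_\co$ within $C\delta$ of the identity carries $\cE_i$ and its opposite to the two Borel subgroups which fix the basis in (P). So the positive weight basis of $W_j$, scaled to unit vectors, is within $C\delta$ of a fixed basis of weight vectors, up to phases. Let $\omega$ be its highest weight vector. Nonnegativity of the matrices gives $0\le u\omega\le uu'\omega$ in each coordinate, which replaces (\ref{monotone}).

Thus for each gap $j$, the highest weight line of $\cF(p)$ in $W_j$ is within $C\delta$ of that of $\cE_i$. These lines embed $G_\co/P_v$ in a product of projective spaces, where $P_v$ is the parabolic subgroup determined by $H(v)$. So $\cF(p)$ is within $C\delta$ of a Borel subgroup contained in $P_v$. The group $P_v$ preserves the top eigenspace of $H(v)$ in $W_k$, which therefore contains the highest weight line of every such Borel subgroup. This proves Proposition \ref{edges} for $G$.

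The proof of Theorem \ref{uniform} now gives $|\lambda-F(\cL)|\le CL/s$ for each $k$, which is the first assertion. The derivation of (\ref{limit}) also applies to $W_k$. The spectral radius there is nonzero by the first assertion, since $L/s$ does not depend on $t$. Taking logarithms gives the second assertion.
\end{proof}

\end{document}
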